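\documentclass[a4paper,11pt,oneside]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[hidelinks]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PER}{\mathrm{PERIOD}}
\newcommand{\LIST}{\mathrm{LIST}}
\newcommand{\Rsim}{R^{\parallel,*}}
\newcommand{\Rone}{R^{\to,*}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\leak}{leak}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Exponential savings from entanglement in two-way quantum communication via tracial moments}
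\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much quantum communication can be saved by prior entanglement when two parties compute a Boolean function. First we consider the problem of deciding whether the pointwise quotient of two maps into $\SL_3(\F_q)$, one held by each party, is periodic. This is a total function of two $n$-bit inputs. With entanglement it can be computed from simultaneous classical messages of $O(\log^2 n)$ bits. We show that without entanglement it requires $\Omega(n^{1/7})$ qubits, for any number of rounds. Then we give a total function for which one entanglement-assisted message of $O(\log n)$ bits suffices, while $n^{\Omega(1)}$ qubits are needed without entanglement. This answers a question of Buhrman and de Wolf and of Brassard, which was recently answered for one-way protocols and remained open for interactive ones. The lower bounds use a tracial moment functional whose value at the identity is a dimension. They also show that efficient protocols can require $n^{1-o(1)}$ qubits of entanglement.
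\end{abstract}

\section{Introduction}

\subsection{Communication with and without entanglement}\label{sec:model}

Two parties who share an entangled state can produce correlations that shared randomness cannot, and these correlations can reduce the communication needed for a distributed computation~\cite{CB97}. In this paper we ask whether a large reduction remains when the parties without entanglement are allowed to exchange qubits back and forth.

Alice receives $x\in\mathcal X$, Bob receives $y\in\mathcal Y$, and they want to evaluate a function $f\colon\mathcal X\times\mathcal Y\to\{0,1\}$. All our functions are \emph{total}, that is, there is no promise on the pair $(x,y)$. If $|\mathcal X|,|\mathcal Y|\le 2^n$ we view $f$ as a function on $\{0,1\}^n\times\{0,1\}^n$, by reading each unused string as some fixed input. Logarithms are in base $2$.

We use the model of Yao~\cite{Yao93} with free shared randomness. For each value of the randomness, a \emph{protocol} specifies a shared pure state, finite dimensional local workspaces of any size, and a sequence of $C$ steps. In each step a prescribed party applies a local unitary, which depends on that party's input, and sends one qubit to the other party. At the end Bob performs a measurement, depending on $y$, and outputs $1$ (accepts) or $0$. The protocol computes $f$ if it errs with probability at most $1/3$ on every input. We call $C$ its \emph{communication}. Its \emph{entanglement} $E$ is the average, over the shared randomness, of the logarithm of the Schmidt rank of the shared state.

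Let $Q(f)$ be the least communication of a protocol for $f$ with $E=0$, and let $Q^*(f)$ be the least communication when $E$ is unrestricted. We also consider two restricted models with unlimited entanglement and classical messages. In the \emph{one-way} model Alice sends a single message to Bob. In the \emph{simultaneous} model each party sends a single message to a referee, who has no input and no share of the entanglement, and who gives the output. Denoting the corresponding numbers of bits by $\Rone(f)$ and $\Rsim(f)$, we have
\[
Q^*(f)\le Q(f)\quad\text{and}\quad Q^*(f)\le\Rone(f)\le\Rsim(f).
\]

The question of how much smaller than $Q(f)$ the parameter $Q^*(f)$ can be was raised by Buhrman and de Wolf~\cite{BdW01} and by Brassard~\cite{Bra03}. Superdense coding~\cite{BW92} can save a factor of two. By a result of Shi and Zhu~\cite{SZ08} the saving is at most exponential:
\begin{equation}\label{eq:SZ}
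Q(f)\le 2^{O(Q^*(f))}.
\end{equation}
For shared randomness the analogous saving is at most an additive $O(\log n)$, by Newman's theorem~\cite{New91}. One difficulty in separating $Q$ from $Q^*$ is that many standard lower bounds on $Q$ are also lower bounds on $Q^*$; see~\cite{LS09}.

Large savings are known in other settings. When both sides of the comparison are simultaneous protocols, exponential savings are shown in~\cite{GKRW06} for a relation and in~\cite{AG23} for a partial function. In~\cite{HLGM25} a relation with distributed outputs is given that needs no communication with entanglement and linear quantum communication without it. The closest result to ours is due to Anselm, Kundu, Lalonde, and Nayak~\cite{AKLN26}. They construct a total function with $\Rone(f)=O(\log n)$ for which every \emph{one-way} quantum protocol without entanglement needs $\Omega(n^{1/3})$ qubits. Their function has an efficient two-way classical protocol. Their first open problem asks for a total function with an exponential separation against two-way quantum protocols, where the entanglement-assisted protocol is two-way, one-way, or even simultaneous. To our knowledge, no gap between $Q$ and $Q^*$ beyond a constant factor was known, even for partial functions.

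We obtain such a separation in all three cases. The next two subsections state the results, and Section~\ref{sec:techniques} describes the proof and the origin of its ingredients.

\subsection{A distributed period problem}

Let $q$ be an odd prime power, let $G=\SL_3(\F_q)$, and let $\Omega$ be a vector space over $\F_2$ with $N$ elements. We multiply and invert maps $g\in G^\Omega$ pointwise, and we write $g^h(\omega)=g(\omega+h)$ for $h\in\Omega$. The \emph{periods} of $g$ form the subspace
\[
\Per(g)=\{h\in\Omega: g^h=g\}.
\]

\begin{definition}
In the problem $\PER_{N,q}$ Alice receives $g\in G^\Omega$ and Bob receives $g'\in G^\Omega$. The output is $1$ if $\Per(g^{-1}g')\ne\{0\}$, and $0$ otherwise.
\end{definition}

Each input can be written with $9N\lceil\log q\rceil$ bits. Entangled parties can run a distributed version of Simon's algorithm~\cite{Sim97}, with communication independent of $q$.

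\begin{restatable*}{proposition}{propUpper}\label{prop:upper}
We have $\Rsim(\PER_{N,q})\le 2\log N\,(\log N+2)$, by a protocol with entanglement $O(N\log N\log q)$.
\end{restatable*}

Our main result is that quantum interaction cannot replace this entanglement.

\begin{restatable*}{theorem}{thmMain}\label{thm:main}
For all large $n$ there are $N$ and $q$ such that the total function $f=\PER_{N,q}$ has $n$-bit inputs and satisfies $\Rsim(f)=O(\log^2 n)$ and $Q(f)=\Omega(n^{1/7})$.
\end{restatable*}

The lower bound applies in particular to classical randomized protocols. Against those, an exponential advantage of entangled simultaneous messages was shown by Gavinsky~\cite{Gav16} for a partial function. He recently also separated two-message quantum protocols from randomized protocols by a total function~\cite{Gav26}. Both of these functions have polylogarithmic $Q(f)$.

For a variant in which Bob holds a list of maps, the upper bound becomes logarithmic.

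\begin{restatable*}{theorem}{thmList}\label{thm:list}
For all large $n$ there is a total function $f$ with $n$-bit inputs that satisfies $\Rone(f)=O(\log n)$ and $Q(f)=\Omega(n^{1/13})$.
\end{restatable*}

Hence~\eqref{eq:SZ} is tight up to the constant in the exponent. We have not tried to optimize the exponents $1/7$ and $1/13$.

\subsection{Bounds on the entanglement dimension}

Theorem~\ref{thm:main} follows from a lower bound on the entanglement of all protocols with little communication.

\begin{restatable*}{theorem}{thmTradeoff}\label{thm:tradeoff}
If a protocol computes $\PER_{N,q}$ with communication $1\le C\le N^{1/5}/40$ and entanglement $E$, then $4C\,(24E+C+3\log N)>\log q$.
\end{restatable*}

Since $Q(\PER_{N,q})$ is bounded in terms of $N$ alone, the entanglement needed for a saving can be far larger than the communication that is saved.

\begin{restatable*}{corollary}{corEnt}\label{cor:ent}
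For all large $n$ there is a total function $f$ with $n$-bit inputs such that $\Rsim(f)=O(\log n)$ and $Q(f)=2^{\Theta(\sqrt{\log n})}$, and such that every protocol for $f$ with communication $2^{o(\sqrt{\log n})}$ has entanglement at least $n^{1-o(1)}$.
\end{restatable*}

The second open problem in~\cite{AKLN26} asks whether a large saving can require entanglement superpolynomial in the unassisted quantum communication, or even in the input length. Corollary~\ref{cor:ent} answers the first part. We do not address the second part.

\subsection{Techniques}\label{sec:techniques}

Gribling, de Laat, and Laurent~\cite{GdLL18} bound the entanglement dimension of a correlation through a tracial linear functional $L$ on noncommutative polynomials. The measurement operators are variables, the state is a further variable $z$, and $L$ models the non-normalized trace. Thus $L(z)=1$, the dimension is $L(1)$, and constraints on the moments of $L$ become lower bounds on the dimension.

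We write our moment bound in their notation, with the observables of one party in a protocol as variables. Instead of solving a semidefinite program, we prove one explicit inequality between a moment of high degree and $L(1)$ (Lemma~\ref{lem:moment}). Its main term only uses $L(z)=1$, and $L(1)$ appears only in an error term. This lets us treat communication and entanglement as separate resources.

To explain what the inequality is used for, define the \emph{derivative} $\partial_h g=g\,(g^h)^{-1}$. We have
\begin{equation}\label{eq:der}
h\in\Per(g^{-1}g')\quad\Longleftrightarrow\quad \partial_h g=\partial_h g'.
\end{equation}
In Section~\ref{sec:leak} we show that a small quantum memory that depends on a random $g$ is almost independent of $\partial_h g$, for a random direction $h$. The period problem is symmetric, so this applies to both parties. In Section~\ref{sec:protocols} we show that the two one-sided statements together exclude interactive protocols: the parties cannot tell independent inputs from inputs that share a derivative in a hidden direction. Section~\ref{sec:sep} contains the protocols and the separations.

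Section~\ref{sec:leak} owes much to~\cite{AKLN26}. The arrays~\eqref{eq:W}, the reduction of trace moments to expectations of scalar products, and the insertion of central elements of a Heisenberg group by a two-party estimate all appear there. In that paper this randomizes one central phase of each array. We need the arrays to behave as if they were entirely independent, and we obtain this by placing the Heisenberg group inside $\SL_3(\F_q)$, where the conjugates of its center mix rapidly. For earlier uses of mixing in such groups see~\cite{Gow08,GV15}. The induction in Section~\ref{sec:protocols} is the quantum cut-and-paste argument of Jain, Radhakrishnan, and Sen~\cite{JRS03}; see also~\cite{NT17}, and~\cite{ABT19,SdW19} for round-by-round arguments for a disjunction of equality tests. The test for equality of group elements in our protocols goes back to Watrous~\cite{Wat00}, and it is combined with shared entanglement in~\cite{AKLN26}. A referee who tests all values of a hidden shift on the same samples appears in~\cite{Gav16}.

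\section{A moment bound for small quantum memories}\label{sec:leak}

\subsection{Setup of the moment functional}

All random variables in this section take finitely many values. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_1$ for the trace norm.

\begin{definition}
Let $p\ge1$ be an integer and $d\ge1$. A family of density matrices $(\rho_x)$ is \emph{$(p,d)$-bounded} if there is a density matrix $\sigma$ of rank at most $d$ with $\rho_x\preceq 4^p\sigma$ for all $x$. For jointly distributed random variables $X$ and $Z$ we set
\[
\leak_{p,d}(X;Z)=\sup\Big\{\E\,\big\|\E[\rho_X\mid Z]-\E[\rho_X]\big\|_1 : (\rho_x)\text{ is $(p,d)$-bounded}\Big\}.
\]
\end{definition}

In our application $p$ is the communication, while $d$ also accounts for the entanglement. We call random variables $W_1,\ldots,W_k$ \emph{$\eta$-independent} if
\[
\Big|\E\prod_{s=1}^k f_s(W_s)-\prod_{s=1}^k\E f_s(W_s)\Big|\le\eta
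\]
for all complex valued functions $f_s$ with $|f_s|\le1$. This property passes to subfamilies.

Let $W_1,\ldots,W_k$ be $\eta$-independent and let $\sigma$ be a density matrix. For each $s$ let $M_s$ be a Hermitian matrix of the same size as $\sigma$, which is a function of $W_s$ and satisfies $\|M_s\|\le1$ and $\E M_s=0$. Consider the tracial linear functional
\[
L(P)=\E\,\Tr P(M_1,\ldots,M_k,\sigma)\quad\text{for}\quad P\in\C\langle x_1,\ldots,x_k,z\rangle.
\]
Then $L(z)=1$, and $L(1)$ is the size of the matrices.

\begin{lemma}\label{lem:moment}
For every integer $p\ge1$ we have
\[
L\big(z\,(x_1+\cdots+x_k)^{2p}\big)\le(\mathrm ekp)^p+\eta\,k^{2p}L(1)^{2p}.
\]
\end{lemma}

\begin{proof}
The left side is the sum of $L(zw)$ over the $k^{2p}$ words $w=x_{s_1}\cdots x_{s_{2p}}$.

Suppose first that no letter occurs exactly once in $w$, so that $w$ uses at most $p$ different letters. If $p\le k$, the number of such words is at most $\binom kp p^{2p}\le(\mathrm ekp)^p$. If $p>k$, it is at most $k^{2p}\le(\mathrm ekp)^p$. For these words we use $|L(zw)|\le 1$, which holds because $\sigma$ is a density matrix and $\|M_s\|\le1$.

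Now suppose that some letter occurs exactly once in $w$. In a basis in which $\sigma$ is diagonal,
\[
L(zw)=\sum_{i_1,\ldots,i_{2p}}\sigma_{i_1i_1}\,\E\big[(M_{s_1})_{i_1i_2}(M_{s_2})_{i_2i_3}\cdots(M_{s_{2p}})_{i_{2p}i_1}\big].
\]
Each product has the form $\prod_s f_s(W_s)$ with $|f_s|\le1$, and the factor belonging to the letter that occurs once has mean zero. So each expectation has modulus at most $\eta$, which gives $|L(zw)|\le\eta L(1)^{2p}$.
\end{proof}

\begin{proposition}\label{prop:leak}
Let $W_1,\ldots,W_k$ be $\eta$-independent functions of a random variable $X$, and let $J$ be uniform in $\{1,\ldots,k\}$ and independent of $X$. If $\eta\le(kd^2)^{-p}$, then
\[
\leak_{p,d}\big(X;(J,W_J)\big)\le 11\sqrt{p/k}.
\]
\end{proposition}

\begin{proof}
Let $(\rho_x)$ be $(p,d)$-bounded with reference state $\sigma$, and write $\rho=\rho_X$. All $\rho_x$ are supported on the range of $\sigma$, so we may assume that the matrices have size at most $d$. Set $\Delta_s=\E[\rho\mid W_s]-\E\rho$. Choose a Hermitian matrix $O_s$, as a function of $W_s$, with $\|O_s\|\le1$ and $\Tr(\Delta_sO_s)=\|\Delta_s\|_1$. With $M_s=(O_s-\E O_s)/2$ and $S=\frac1k\sum_sM_s$, the quantity to be bounded is
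\[
\frac1k\sum_s\E\|\Delta_s\|_1=\frac1k\sum_s\E\Tr\big((\rho-\E\rho)O_s\big)=2\,\E\Tr(\rho S).
\]
Using Jensen's inequality, then $\rho\preceq4^p\sigma$ and $S^{2p}\succeq0$, and then Lemma~\ref{lem:moment} with $L(1)\le d$, we get
\[
\big(\E\Tr(\rho S)\big)^{2p}\le\E\Tr(\rho S^{2p})\le4^p\,\E\Tr(\sigma S^{2p})\le4^p\big((\mathrm ep/k)^p+k^{-p}\big).
\]
Hence $2\,\E\Tr(\rho S)\le4(\sqrt{\mathrm e}+1)\sqrt{p/k}\le11\sqrt{p/k}$.
\end{proof}

\subsection{Background on transvections and incidences}

We will use two standard estimates. Short proofs are included in Appendix~\ref{sec:app}.

For distinct $i,j\in\{1,2,3\}$ and $\alpha\in\F_q$, let $e_{ij}(\alpha)\in G$ be the identity matrix with an additional entry $\alpha$ in position $(i,j)$. These matrices generate $G$. The matrices $e_{13}(\gamma)$ commute with all $e_{12}(\alpha)$ and $e_{23}(\beta)$, and
\begin{equation}\label{eq:comm}
e_{12}(\alpha)\,e_{23}(\beta)=e_{13}(\alpha\beta)\,e_{23}(\beta)\,e_{12}(\alpha).
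\end{equation}
A \emph{transvection} is an element $a\in G$ for which $a-I$ has rank one. The transvections form a single conjugacy class of $G$.

\begin{lemma}\label{lem:trans}
Let $T$ be the operator on $L^2(G)$ given by $(Tf)(w)=\E_a f(aw)$, where $a$ is a uniformly random transvection. Then $T$ is self-adjoint, and its eigenvalues on the functions with mean zero have modulus at most $4/(q-1)$.
\end{lemma}

The second estimate is the expansion of the point-line incidence graph of the plane $\F_q^2$.

\begin{lemma}\label{lem:inc}
Let $A,B\colon\F_q^2\to\C$ satisfy $|A|,|B|\le1$. For independent uniform $\alpha,\beta,\gamma\in\F_q$ we have
\[
\big|\E\,A(\alpha,\gamma)B(\beta,\gamma+\alpha\beta)-\E A\cdot\E B\big|\le q^{-1/2}.
\]
\end{lemma}

\subsection{Decoupling results}

Let $V$ be a finite vector space over $\F_2$ and let $u,v\in G^V$ be independent and uniform. For $s\in V$ define the array $W_s\in G^V$ by
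\begin{equation}\label{eq:W}
W_s(x)=u(x)\,v(x+s)\quad\text{for}\quad x\in V.
\end{equation}
Each $W_s$ is uniform in $G^V$. Together the arrays have $|V|^2$ entries, which are determined by only $2|V|$ group elements. We show that products of bounded functions cannot detect this dependence when $q$ is large.

\begin{proposition}\label{prop:decouple}
The arrays $(W_s)_{s\in V}$ are $\eta$-independent with $\eta=22\,|V|^2q^{-1/2}$.
\end{proposition}

\begin{proof}
Let $f_s\colon G^V\to\C$ satisfy $|f_s|\le1$, and suppose that $f=f_{s_0}$ has mean zero for some $s_0\in V$. We will show that
\begin{equation}\label{eq:goal}
\Big|\E\prod_sf_s(W_s)\Big|\le11\,|V|\,q^{-1/2}.
\end{equation}
This suffices. Indeed, for general $f_s$ we replace the $|V|$ functions by their means one at a time, and bound each change by applying~\eqref{eq:goal} with $(f_s-\E f_s)/2$ as the function of mean zero.

For a map $\theta\colon V\times V\to\F_q$ define
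\[
W_s^\theta(x)=u(x)\,e_{13}\big(\theta(x,x+s)\big)\,v(x+s)\quad\text{and}\quad\Phi(\theta)=\E\prod_sf_s(W_s^\theta),
\]
so that~\eqref{eq:goal} is a bound on $|\Phi(0)|$.

\smallskip
\emph{Step 1: changing $\theta$ on a block.} For a linear form $\varphi\colon V\to\F_2$ and $i,j\in\F_2$, let $\mathbf 1_{\varphi,i,j}$ be the indicator function of the block $\{(x,y):\varphi(x)=i,\ \varphi(y)=j\}$. We claim that
\begin{equation}\label{eq:block}
|\Phi(\theta+\xi\mathbf 1_{\varphi,i,j})-\Phi(\theta)|\le2q^{-1/2}\quad\text{for all $\theta$ and all $\xi\in\F_q$}.
\end{equation}
Take $\alpha,\beta,\gamma\in\F_q$ uniform and independent of each other and of $u,v$, and set
\[
a_0=I,\quad a_1=e_{13}(\gamma)\,e_{12}(-\alpha)\,e_{23}(-\beta),\quad b_0=e_{12}(\alpha),\quad b_1=e_{23}(\beta).
\]
By~\eqref{eq:comm} we have
\begin{align}
a_0b_0&=e_{12}(\alpha), & a_1b_1&=e_{13}(\gamma)\,e_{12}(-\alpha),\label{eq:equal}\\
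a_0b_1&=e_{23}(\beta), & a_1b_0&=e_{13}(\gamma+\alpha\beta)\,e_{23}(-\beta).\label{eq:unequal}
\end{align}
Let $\iota(x)$ be $1$ if $\varphi(x)=i$ and $0$ otherwise, and let $\iota'(y)$ be $1$ if $\varphi(y)=j$ and $0$ otherwise. Replacing $u(x)$ by $u(x)a_{\iota(x)}$ and $v(y)$ by $b_{\iota'(y)}v(y)$ does not change the distribution of $(u,v)$. Since $a_0$ and $a_1$ commute with $e_{13}(\cdot)$, this substitution turns $W_s^\theta(x)$ into
\[
u(x)\,e_{13}\big(\theta(x,x+s)\big)\,a_{\iota(x)}b_{\iota'(x+s)}\,v(x+s).
\]
If $\varphi(s)=i+j$, then $\iota(x)=\iota'(x+s)$ for all $x$, so this array involves only the products~\eqref{eq:equal}. If $\varphi(s)\ne i+j$, it involves only the products~\eqref{eq:unequal}. Hence, for fixed $u$ and $v$, the product defining $\Phi(\theta)$ has the form
\[
A(\alpha,\gamma)\,B(\beta,\gamma+\alpha\beta)\quad\text{with}\quad|A|,|B|\le1,
\]
where $A$ collects the factors with $\varphi(s)=i+j$. The block consists precisely of the positions at which $a_1b_1$ occurs. So the product defining $\Phi(\theta+\xi\mathbf 1_{\varphi,i,j})$ is $A(\alpha,\gamma+\xi)B(\beta,\gamma+\alpha\beta)$. By Lemma~\ref{lem:inc}, the averages of both products over $\alpha,\beta,\gamma$ are within $q^{-1/2}$ of $\E A\cdot\E B$. Averaging over $u$ and $v$ gives~\eqref{eq:block}.

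\smallskip
\emph{Step 2: changing a single array.} Let $\theta_0$ be the indicator function of $\{(x,y):x+y=s_0\}$. Since $q$ is odd, $|V|$ is invertible in $\F_q$, and over $\F_q$ we have
\[
\theta_0=|V|^{-1}\sum_\varphi\sum_{i,j\in\F_2}(-1)^{i+j+\varphi(s_0)}\,\mathbf 1_{\varphi,i,j}.
\]
This sum has $4|V|$ terms, so~\eqref{eq:block} gives $|\Phi(\xi\theta_0)-\Phi(0)|\le8|V|q^{-1/2}$ for all $\xi\in\F_q$. The choice $\theta=\xi\theta_0$ leaves the arrays with $s\ne s_0$ unchanged, and it replaces $W_{s_0}$ by the array $w_\xi(x)=u(x)e_{13}(\xi)v(x+s_0)$. Averaging over $\xi$ and using the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:step2}
|\Phi(0)|\le8|V|q^{-1/2}+\Big(\E_{u,v}\big|\E_\xi f(w_\xi)\big|^2\Big)^{1/2}.
\end{equation}

\smallskip
\emph{Step 3: mixing.} For $\xi,\xi'\in\F_q$ we have
\[
w_\xi(x)=u(x)\,e_{13}(\xi-\xi')\,u(x)^{-1}\cdot w_{\xi'}(x),
\]
and $w_{\xi'}$ is uniform in $G^V$ and independent of $u$. If $\xi\ne\xi'$, then $w_\xi$ is therefore obtained from $w_{\xi'}$ by multiplying the entries by independent uniform transvections. In that case
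\[
\E_{u,v}\,f(w_\xi)\overline{f(w_{\xi'})}=\langle T^{\otimes V}f,f\rangle,
\]
where the inner product is taken with respect to the uniform probability measure. The operator $T$ is a contraction and $f$ has mean zero, so by Lemma~\ref{lem:trans} this has modulus at most $4/(q-1)$. Thus
\[
\E_{u,v}\big|\E_\xi f(w_\xi)\big|^2\le\frac1q+\Big(1-\frac1q\Big)\frac4{q-1}=\frac5q.
\]
Together with~\eqref{eq:step2} this proves~\eqref{eq:goal}.
\end{proof}

We now apply this to derivatives. Let
\[
\Omega=\F_2^\ell\times\F_2^r,\qquad k=2^r,\qquad N=|\Omega|=2^\ell k,
\]
where $\ell,r\ge1$. For $\mathbf s=(s_1,\ldots,s_\ell)\in(\F_2^r)^\ell$ set $h_i=(\delta_i,s_i)$, where $\delta_i$ is the $i$th unit vector of $\F_2^\ell$, and let $K_{\mathbf s}$ be the $\ell$-dimensional space spanned by $h_1,\ldots,h_\ell$. Define
\[
\zeta(\mathbf s,g)=(\mathbf s,\partial_{h_1}g,\ldots,\partial_{h_\ell}g).
\]
By~\eqref{eq:der} we have
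\begin{equation}\label{eq:zeta}
\zeta(\mathbf s,g)=\zeta(\mathbf s,g')\quad\Longleftrightarrow\quad K_{\mathbf s}\subseteq\Per(g^{-1}g').
\end{equation}
For the period problem we only need $\ell=1$. Larger $\ell$ is used for Theorem~\ref{thm:list}.

\begin{proposition}\label{prop:hide}
Let $g\in G^\Omega$ and $\mathbf s\in(\F_2^r)^\ell$ be independent and uniform. If $\log q\ge4p\,(\log d+3\log N)$, then
\[
\leak_{p,d}\big(g;\zeta(\mathbf s,g)\big)\le11\,\ell\sqrt{p/k}.
\]
\end{proposition}

\begin{proof}
Let $(\rho_g)$ be $(p,d)$-bounded, and set $Z_i=(s_1,\ldots,s_i,\partial_{h_1}g,\ldots,\partial_{h_i}g)$ for $0\le i\le\ell$. By the triangle inequality it suffices to show, for $1\le i\le\ell$, that
\begin{equation}\label{eq:chain}
\E\,\big\|\E[\rho_g\mid Z_i]-\E[\rho_g\mid Z_{i-1}]\big\|_1\le11\sqrt{p/k}.
\end{equation}
We prove this conditionally on each value of $Z_{i-1}$. Let $K$ be the span of $h_1,\ldots,h_{i-1}$ and fix a map $g_0$ consistent with this value. By~\eqref{eq:der} we then have $g=g_0c$, where $c$ is uniform among the maps that are constant on the cosets of $K$. The vector $s_i$ is still uniform and independent of $c$.

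The vectors in $\Omega$ whose first $i-1$ coordinates vanish form a complement of $K$. Write this complement as $\F_2\times V$ with $V=\F_2^{\ell-i}\times\F_2^r$. It contains $h_i=(1,\bar s_i)$, where $\bar s_i=(0,s_i)\in V$. The maps $u(x)=c(0,x)$ and $v(x)=c(1,x)^{-1}$ are independent and uniform in $G^V$, and they determine $g$. Define the arrays $W_s$ by~\eqref{eq:W}. The map $\partial_{h_i}c$ is constant on the cosets of $K$, and
\[
\partial_{h_i}c\,(0,x)=W_{\bar s_i}(x),\qquad\partial_{h_i}c\,(1,x+\bar s_i)=W_{\bar s_i}(x)^{-1}.
\]
Since $\partial_{h_i}g=g_0\,(\partial_{h_i}c)\,(g_0^{h_i})^{-1}$, the pairs $(s_i,\partial_{h_i}g)$ and $(s_i,W_{\bar s_i})$ determine each other.

We have $|V|\le N/2$ and $\sqrt q\ge d^{2p}N^{6p}$. So, by Proposition~\ref{prop:decouple}, the $k$ arrays $W_{(0,s)}$ with $s\in\F_2^r$ are $\eta$-independent with
\[
\eta\le6N^2d^{-2p}N^{-6p}\le(kd^2)^{-p}.
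\]
Now~\eqref{eq:chain} follows from Proposition~\ref{prop:leak}.
\end{proof}

\section{Bounding interactive protocols}\label{sec:protocols}

Throughout this section $X\in\mathcal X$, $Y\in\mathcal Y$, and $Z$ are finite random variables such that $X$ and $Y$ are independent conditionally on $Z$. We let $X'$ and $Y'$ be independent, with the distributions of $X$ and $Y$. We show that if neither input leaks $Z$ to a bounded memory, then protocols cannot distinguish $(X,Y)$ from $(X',Y')$.

\subsection{The states held by one party}

Fix a protocol without shared randomness, with communication $C\ge1$ and a shared state of Schmidt rank $D$. We give each party an input register, and we let all operations of that party be controlled on this register. A party \emph{runs on a distribution} $\mu$ if the input register starts in the state $\sum_x\sqrt{\mu(x)}\,|x\rangle$. If both parties run on distributions, then the acceptance probability is the one for independent inputs with these distributions.

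The next lemma uses the decomposition of Yao and Kremer~\cite{Yao93,Kre95}.

\begin{lemma}\label{lem:bounded}
Let Bob run on a fixed distribution, and let $\rho_x$ be the reduced state of all his registers after $t\le C$ steps when Alice has input $x$. Then $(\rho_x)$ is $(C,2^CD)$-bounded. The same holds with the roles of the parties exchanged.
\end{lemma}

\begin{proof}
We treat $x$ as a parameter of Alice's unitaries. The initial vector $\psi$ of all other registers does not depend on $x$, and Bob's reduced state $\sigma_0$ of $\psi$ has rank $D$.

Expanding the transmitted qubit in the standard basis writes each step as a sum of two tensor products of contractions. In the term indexed by $b\in\{0,1\}$, the sender applies the local unitary followed by $\langle b|$ on that qubit, and the receiver appends $|b\rangle$. So the state after $t$ steps is
\[
\psi_x=\sum_{w\in\{0,1\}^t}\psi_{x,w}\quad\text{with}\quad\psi_{x,w}=(A_{x,w}\otimes B_w)\psi,
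\]
where $A_{x,w}$ and $B_w$ are contractions and $B_w$ does not depend on $x$. The Cauchy--Schwarz inequality gives $\psi_x\psi_x^*\preceq2^t\sum_w\psi_{x,w}\psi_{x,w}^*$. Tracing out Alice's registers and using $A_{x,w}^*A_{x,w}\preceq I$, we get
\[
\rho_x\preceq2^t\sum_wB_w\sigma_0B_w^*.
\]
The right side does not depend on $x$, and it has trace at most $4^t$ and rank at most $2^tD$. Normalizing it gives the required state $\sigma$.
\end{proof}

\subsection{From one-sided bounds to two-way bounds}

We use the following consequence of Uhlmann's theorem~\cite{Uhl76} and the Fuchs--van de Graaf inequality~\cite{FvdG99}. If $\psi$ and $\psi'$ are unit vectors in a finite dimensional space $H_1\otimes H_2$, with reduced states $\rho$ and $\rho'$ on $H_2$, then there is a unitary $U$ on $H_1$ with
\begin{equation}\label{eq:uhl}
\|\psi'-(U\otimes I)\psi\|^2\le\|\rho'-\rho\|_1.
\end{equation}

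\begin{proposition}\label{prop:twoway}
Let $d\ge2^CD$, and suppose that $\leak_{C,d}(X;Z)\le\varepsilon$ and $\leak_{C,d}(Y;Z)\le\varepsilon$. Then the acceptance probabilities of the protocol on $(X,Y)$ and on $(X',Y')$ differ by at most $5C\sqrt\varepsilon$.
\end{proposition}

\begin{proof}
Fix a value $z$ of $Z$. We consider four runs of the protocol, whose states after $t$ steps we denote by $\Psi_t$, $\Psi_t^A$, $\Psi_t^B$, and $\Psi_t^{AB}$. A party named in the superscript runs on the distribution of its input conditioned on $Z=z$, and a party not named runs on the unconditioned distribution. In particular, $\Psi_t$ does not depend on $z$.

Let $\rho_x$ be as in Lemma~\ref{lem:bounded}, with Bob running on the distribution of $Y$. Since Alice keeps her input register, Bob's reduced states of $\Psi_t$ and $\Psi_t^A$ are $\E[\rho_X]$ and $\E[\rho_X\mid Z=z]$. The analogous statement holds for Alice's reduced states of $\Psi_t$ and $\Psi_t^B$. By Lemma~\ref{lem:bounded} and~\eqref{eq:uhl}, there are unitaries $U_t$ and $V_t$, depending on $z$ and acting on the registers held after $t$ steps by Alice and Bob respectively, such that
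\[
a_t=\|\Psi_t^A-U_t\Psi_t\|\quad\text{and}\quad b_t=\|\Psi_t^B-V_t\Psi_t\|
\]
satisfy $\E_z\,a_t^2\le\varepsilon$ and $\E_z\,b_t^2\le\varepsilon$. Set
\[
c_t=\|\Psi_t^{AB}-U_tV_t\Psi_t\|.
\]
For $t=0$ we choose $U_0$ and $V_0$ to act on the input registers only, in such a way that $a_0=b_0=c_0=0$. We claim that
\begin{equation}\label{eq:rec}
c_{t+1}\le c_t+a_t+a_{t+1}+b_t+b_{t+1}.
\end{equation}

By symmetry we may assume that Alice acts in step $t+1$. In all four runs she applies the same controlled unitary $R$, after which one of her qubits belongs to Bob. The unitary $V_t$ commutes with $R$, $U_t$, and $U_{t+1}$. Comparing with $\Psi_{t+1}^A=R\Psi_t^A$ gives
\[
\|RU_t\Psi_t-U_{t+1}\Psi_{t+1}\|\le a_t+a_{t+1}.
\]
Since $V_t\Psi_{t+1}=RV_t\Psi_t$, comparing with $\Psi_{t+1}^B=R\Psi_t^B$ gives
\[
\|V_t\Psi_{t+1}-V_{t+1}\Psi_{t+1}\|\le b_t+b_{t+1}.
\]
Hence the distances between consecutive vectors in the sequence
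\[
\Psi_{t+1}^{AB},\qquad RU_tV_t\Psi_t=V_tRU_t\Psi_t,\qquad V_tU_{t+1}\Psi_{t+1}=U_{t+1}V_t\Psi_{t+1},\qquad U_{t+1}V_{t+1}\Psi_{t+1}
\]
are at most $c_t$, $a_t+a_{t+1}$, and $b_t+b_{t+1}$. This proves~\eqref{eq:rec}. It follows that $\E_z\,c_C\le4C\sqrt\varepsilon$, and therefore
\[
\E_z\|\Psi_C^{AB}-U_C\Psi_C^B\|\le\E_z(c_C+b_C)\le5C\sqrt\varepsilon.
\]

The acceptance probabilities of two unit vectors differ by at most their distance, and $U_C$ does not affect Bob's final measurement. Averaged over $z$, the acceptance probability of $\Psi_C^{AB}$ is that of $(X,Y)$, by conditional independence. Averaged over $z$, the acceptance probability of $\Psi_C^B$ is that of $(X',Y')$. This completes the proof.
\end{proof}

We now allow shared randomness again.

\begin{corollary}\label{cor:criterion}
Let $f\colon\mathcal X\times\mathcal Y\to\{0,1\}$ satisfy
\begin{equation}\label{eq:hard}
\Pr[f(X,Y)=0]+\Pr[f(X',Y')=1]\le1/24.
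\end{equation}
Let $C\ge1$ be an integer, let $E\ge0$, and set $d=2^{C+24E}$. If $\leak_{C,d}(X;Z)$ and $\leak_{C,d}(Y;Z)$ are at most $1/(500C^2)$, then no protocol with communication at most $C$ and entanglement at most $E$ computes $f$.
\end{corollary}

\begin{proof}
Suppose there is such a protocol, and pad it so that it has exactly $C$ steps. By~\eqref{eq:hard} its acceptance probabilities on $(X,Y)$ and $(X',Y')$ differ by at least $1/3-1/24=7/24$. By Markov's inequality, the Schmidt rank exceeds $2^{24E}$ with probability at most $1/24$ over the shared randomness. Proposition~\ref{prop:twoway} applies to all other values of the randomness. So the difference is at most $5/\sqrt{500}+1/24<7/24$, a contradiction.
\end{proof}

To combine this with Section~\ref{sec:leak}, we note that $32^{5/2}>5500$, and hence
\begin{equation}\label{eq:numbers}
k\ge\ell^2(32C)^5\quad\Longrightarrow\quad11\,\ell\sqrt{C/k}\le\frac1{500C^2}.
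\end{equation}

\section{Separating the communication parameters}\label{sec:sep}

\subsection{A synchronous correlation for the period problem}\label{sec:upper}

Identify $\Omega$ with $\F_2^{\log N}$ and set $\mathcal S=\Omega\times G^\Omega$. For $g\in G^\Omega$ and $h\in\Omega$, let $\pi_g(h)$ be the permutation matrix on $\C^{\mathcal S}$ of the map
\[
(\omega,w)\mapsto\big(\omega+h,\ (\partial_hg)\,w^h\big).
\]
Since $(\partial_hg)(\partial_{h'}g)^h=\partial_{h+h'}g$, the map $\pi_g$ is a representation of $\Omega$. So the matrices $\pi_g(h)$, for fixed $g$, are commuting real symmetric involutions.

The permutations $\pi_g(h)$ and $\pi_{g'}(h')$ are equal if $h=h'$ and $\partial_hg=\partial_hg'$, and otherwise they differ at every point. Writing $\tau$ for the normalized trace and using~\eqref{eq:der}, we get
\begin{equation}\label{eq:trace}
\tau\big(\pi_g(h)\pi_{g'}(h')\big)=
\begin{cases}1&\text{if }h=h'\in\Per(g^{-1}g'),\\0&\text{otherwise.}\end{cases}
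\end{equation}
For each $g$, the matrices
\[
P_g^a=\frac1N\sum_{h\in\Omega}(-1)^{a\cdot h}\,\pi_g(h)\qquad(a\in\Omega)
\]
are real symmetric projectors that sum to the identity, and $\tau(P_g^a)=1/N$.

\propUpper
\begin{proof}
The parties share the maximally entangled state on $\C^{\mathcal S}\otimes\C^{\mathcal S}$. Alice measures $\{P_g^a\}_a$ and Bob measures $\{P_{g'}^b\}_b$. Let $H=\Per(g^{-1}g')$. By~\eqref{eq:trace}, the outcome $(a,b)$ has probability
\[
\tau(P_g^aP_{g'}^b)=\frac1{N^2}\sum_{h\in H}(-1)^{(a+b)\cdot h},
\]
which is $|H|/N^2$ if $a+b\in H^\perp$ and $0$ otherwise. So $a+b$ is uniform in $H^\perp$.

The parties do this on $\log N+2$ copies of the state and send all outcomes to the referee. The referee outputs $0$ if the sums $a+b$ span $\Omega$, and $1$ otherwise. If $H\ne\{0\}$, the output is always $1$. If $H=\{0\}$, a union bound over the $N-1$ hyperplanes shows that the output is $1$ with probability less than $1/4$. Each copy has Schmidt rank $|\mathcal S|\le Nq^{9N}$, which gives the bound on the entanglement.
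\end{proof}

\subsection{Lower bounds for the period problem}

\thmTradeoff
\begin{proof}
Suppose that $\log q\ge4C(24E+C+3\log N)$. We use the notation of Proposition~\ref{prop:hide} with $\ell=1$ and $k=N/2$. Note that $k\ge(40C)^5/2\ge(32C)^5$.

Choose $g$ and $\mathbf s$ independently and uniformly, set $Z=\zeta(\mathbf s,g)$, and choose $g'$ uniformly among the maps with $\zeta(\mathbf s,g')=Z$. Then $X=g$ and $Y=g'$ are independent conditionally on $Z$, and $(X,Z)$ and $(Y,Z)$ have the same distribution. Set $d=2^{C+24E}$. By Proposition~\ref{prop:hide} with $p=C$, and by~\eqref{eq:numbers}, both $\leak_{C,d}(X;Z)$ and $\leak_{C,d}(Y;Z)$ are at most $1/(500C^2)$.

By~\eqref{eq:zeta} the function always takes the value $1$ on $(X,Y)$. For independent uniform inputs, a given $h\ne0$ is a period of the quotient with probability at most $1/|G|$. So the value on $(X',Y')$ is $1$ with probability at most $N/|G|$, which is at most $1/24$ because $|G|\ge q\ge N^{12}$. Thus~\eqref{eq:hard} holds, and the existence of the protocol contradicts Corollary~\ref{cor:criterion}.
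\end{proof}

In the next two proofs, once $N$ is chosen, we let $q$ be the largest power of $3$ with $9N\lceil\log q\rceil\le n$. Then $\PER_{N,q}$ has $n$-bit inputs and $\log q=\Theta(n/N)$.

\thmMain
\begin{proof}
Let $N$ be the largest power of $2$ with $N\le n^{5/7}$, so that $\log q=\Theta(n^{2/7})$. The upper bound is Proposition~\ref{prop:upper}. Consider a protocol with communication $C\ge1$ and $E=0$. By Theorem~\ref{thm:tradeoff} we have $C>N^{1/5}/40$ or $4C(C+3\log N)>\log q$. In both cases $C=\Omega(n^{1/7})$.
\end{proof}

\corEnt
\begin{proof}
Take $f=\PER_{N,q}$ with $N=2^{\lceil\sqrt{\log n}\rceil}$, so that $\log q=n^{1-o(1)}$. Proposition~\ref{prop:upper} gives $\Rsim(f)=O(\log n)$. Let $C=\lfloor N^{1/5}/40\rfloor$. By Theorem~\ref{thm:tradeoff}, every protocol for $f$ with communication at most $C$ has
\[
24E>\frac{\log q}{4C}-C-3\log N=n^{1-o(1)}.
\]
In particular $Q(f)>C$. On the other hand, by~\eqref{eq:der} the parties can compute $f$ by testing $\partial_hg=\partial_hg'$ for each $h\ne0$. Comparing $\log N+2$ shared random parities for each $h$ gives $Q(f)=O(N\log N)$.
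\end{proof}

\subsection{A variant with logarithmic communication}

The protocol of Proposition~\ref{prop:upper} needs about $\log N$ samples because each sample excludes a false period only with probability $1/2$. A constant number of samples suffices if the candidates are large subspaces of periods, taken from a short list.

Let $\ell\ge4$ and $r=6\ell$. As before $\Omega=\F_2^\ell\times\F_2^r$, so that $k=2^{6\ell}$ and $N=2^{7\ell}$. A \emph{list} is a sequence of $k$ pairs $(\mathbf s_j,g_j)$ with $\mathbf s_j\in(\F_2^r)^\ell$ and $g_j\in G^\Omega$, and we write $K_j=K_{\mathbf s_j}$. We call the list \emph{separated} if for every $g\in G^\Omega$ there is at most one $j$ with $K_j\cap\Per(g^{-1}g_j)\ne\{0\}$.

\begin{definition}
In the problem $\LIST_{\ell,q}$ Alice receives $g\in G^\Omega$ and Bob receives a list. The output is $1$ if the list is separated and $K_j\subseteq\Per(g^{-1}g_j)$ for some $j$, and $0$ otherwise.
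\end{definition}

This is a total function, and Bob can decide by himself whether his list is separated. The following protocol combines remote state preparation~\cite{BDSSTW01}, used as in~\cite{AKLN26}, with a spectral threshold test for a disjunction, used as in~\cite{Gav26}; see also~\cite{HLM17}.

\begin{proposition}\label{prop:listupper}
We have $\Rone(\LIST_{\ell,q})\le7\log N+2$.
\end{proposition}

\begin{proof}
The parties share $3N^7$ copies of the maximally entangled state with local space $(\C^{\mathcal S})^{\otimes7}$. On each copy Alice measures whether her half lies in the range of $P=(P_g^0)^{\otimes7}$. Each measurement succeeds independently with probability $N^{-7}$. She sends the index of the first success, or reports that there is none, which takes at most $7\log N+2$ bits. The probability of no success is at most $\mathrm e^{-3}<1/20$.

If there is no success, or if the list is not separated, Bob outputs $0$. Otherwise his half of the indicated copy is in the state $\rho=P/\Tr(P)$. He forms the projectors
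\[
R_j=\Big(2^{-\ell}\sum_{h\in K_j}\pi_{g_j}(h)\Big)^{\otimes7}
\]
and their sum $S=\sum_jR_j$. Let $\Pi$ be the spectral projector of $S$ for the eigenvalues below $1/4$. Bob measures $\{\Pi,I-\Pi\}$ and accepts on the second outcome. By~\eqref{eq:trace},
\[
\Tr(\rho R_j)=\big(2^{-\ell}\,|K_j\cap\Per(g^{-1}g_j)|\big)^7.
\]

If the correct output is $1$, then $\Tr(\rho R_j)=1$ for some $j$, so $\rho=R_j\rho R_j$. Hence
\[
\Tr(\rho\Pi)\le\|R_j\Pi R_j\|=\|\Pi R_j\Pi\|\le\|\Pi S\Pi\|\le1/4,
\]
and the total error is at most $1/4+1/20<1/3$.

If the correct output is $0$ and the list is separated, then $\Tr(\rho R_j)\le2^{-7}$ for all $j$, and $\Tr(\rho R_j)=2^{-7\ell}$ for all $j$ but at most one. Since $I-\Pi\preceq4S$, Bob accepts with probability at most $4(2^{-7}+2^{-\ell})<1/3$.
\end{proof}

\begin{proposition}\label{prop:listlower}
Let $C\ge1$ be an integer with $k\ge\ell^2(32C)^5$ and $\log q\ge4C(C+3\log N)$. Then $Q(\LIST_{\ell,q})>C$.
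\end{proposition}

\begin{proof}
Let $Y$ be a uniformly random list and set $\zeta_j=\zeta(\mathbf s_j,g_j)$. Let $J$ be an independent uniform index and set $Z=(J,\zeta_J)$. Choose $X=g$ uniformly among the maps with $\zeta(\mathbf s_J,g)=\zeta_J$. Then $X$ and $Y$ are independent conditionally on $Z$. We apply Corollary~\ref{cor:criterion} with $E=0$ and $d=2^C$.

The variables $J$, $\mathbf s_J$, and $g$ are independent and uniform, and $Z=(J,\zeta(\mathbf s_J,g))$. So Proposition~\ref{prop:hide} gives $\leak_{C,d}(X;Z)\le11\ell\sqrt{C/k}$. The variables $\zeta_1,\ldots,\zeta_k$ are independent, so Proposition~\ref{prop:leak} with $\eta=0$ gives $\leak_{C,d}(Y;Z)\le11\sqrt{C/k}$. By~\eqref{eq:numbers} both are at most $1/(500C^2)$.

It remains to check~\eqref{eq:hard}. By~\eqref{eq:zeta}, the value on $(X,Y)$ is $1$ unless $Y$ is not separated. In that case there are $j\ne j'$, nonzero $h\in K_j$ and $h'\in K_{j'}$, and a map $\tilde g$, such that $c=\tilde g^{-1}g_j$ has period $h$ and $c'=\tilde g^{-1}g_{j'}$ has period $h'$. Then $w=g_j^{-1}g_{j'}=c^{-1}c'$ satisfies
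\[
w(0)=w(h)\quad\text{if }h=h',\qquad w(0)w(h')^{-1}=w(h)w(h+h')^{-1}\quad\text{if }h\ne h'.
\]
Condition on $\mathbf s_1,\ldots,\mathbf s_k$ and fix $j,j',h,h'$. The map $w$ is uniform and the points in the relevant equation are distinct, so this equation holds with probability $1/|G|$. Hence $Y$ fails to be separated with probability at most $k^24^\ell/|G|=N^2/|G|$. The value on $(X',Y')$ is $1$ with probability at most $k/|G|$. Since $|G|\ge q\ge N^{12}$, the sum of these two probabilities is at most $1/24$.
\end{proof}

\thmList
\begin{proof}
For each $\ell$ let $q$ be the smallest power of $3$ with $\log q\ge k^{2/5}$. Since $N=k^{7/6}$, the inputs of $\LIST_{\ell,q}$ can be written with $k(\ell r+9N\lceil\log q\rceil)=\Theta(k^{77/30})$ bits. Take the largest $\ell$ for which this number is at most $n$, and let $f=\LIST_{\ell,q}$. Then $k=\Theta(n^{30/77})$, and Proposition~\ref{prop:listupper} gives $\Rone(f)=O(\log n)$.

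Set $C=\lfloor(k/\ell^2)^{1/5}/32\rfloor$. We have $C(C+3\log N)=o(k^{2/5})$, so Proposition~\ref{prop:listlower} applies for large $n$. It gives $Q(f)>C=n^{6/77-o(1)}$, and $6/77>1/13$.
\end{proof}

\appendix

\section{Transvections and incidences}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:trans}]
The transvections form a conjugacy class that is closed under inversion. So $T$ is self-adjoint, and its eigenvalues on the functions of mean zero are the real numbers $\kappa=\chi(a)/\chi(1)$, where $a$ is a transvection and $\chi$ is the character of a nontrivial irreducible representation. Fix such a representation and let $m=\chi(1)$.

Consider the six subgroups $\{e_{ij}(\alpha):\alpha\in\F_q\}$ in the order $ij=12,13,23,21,31,32$, and let $F_1,\ldots,F_6$ be their spaces of fixed vectors. Averaging $\chi$ over each subgroup gives
\[
\dim F_i=\mu m,\quad\text{where}\quad\mu=q^{-1}+(1-q^{-1})\kappa.
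\]
Consecutive positions in this order share a row or a column. Hence two consecutive subgroups generate a group of order $q^2$ in which all elements other than $I$ are transvections. This gives $\dim(F_i\cap F_{i+1})=(q^{-2}+(1-q^{-2})\kappa)m$, and so
\[
\dim F_i-\dim(F_i\cap F_{i+1})=(1-\mu)\,m/q\le m/q.
\]
It follows that $\dim(F_1\cap\cdots\cap F_6)\ge\mu m-5m/q$. The six subgroups generate $G$, so this intersection is $\{0\}$. Therefore $0\le\mu\le5/q$, which means $-1/(q-1)\le\kappa\le4/(q-1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inc}]
Set $B_0=B-\E B$ and $b(\beta)=\E_\gamma B_0(\beta,\gamma)$. Then $\E|B_0|^2\le1$ and $\sum_\beta b(\beta)=0$. By the Cauchy--Schwarz inequality, the square of the quantity to be bounded is at most $\E_{\alpha,\gamma}|\E_\beta B_0(\beta,\gamma+\alpha\beta)|^2$. For $\beta\ne\beta'$, the elements $\gamma+\alpha\beta$ and $\gamma+\alpha\beta'$ are independent and uniform. So this expectation equals
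\[
\frac1q\,\E|B_0|^2+\frac1{q^2}\sum_{\beta\ne\beta'}b(\beta)\overline{b(\beta')}=\frac1q\,\E|B_0|^2-\frac1{q^2}\sum_\beta|b(\beta)|^2\le\frac1q.\qedhere
\]
\end{proof}

\end{document}
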